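\documentclass{amsart}
\usepackage{amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Hy}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}

\begin{document}
\title{Hyperbolic manifolds and $(\Z_2)^k$-actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mathfrak N_n^G$ be the unoriented cobordism group of smooth actions of $G=(\Z_2)^k$ on closed $n$-manifolds, where $n\geq 2$. By combining a count of fixed points on a moduli space of lattices over $\Z[\sqrt2]$ with an equivariant cutting construction,
\begin{enumerate}
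\item[$\bullet$] we prove that every class in $\mathfrak N_n^G$ contains an isometric action on a closed hyperbolic manifold, and that this remains true for actions carrying equivariant vector bundles;
\item[$\bullet$] we construct an explicit arithmetic hyperbolic manifold that is equivariantly cobordant to $\R P^n$ with its linear $(\Z_2)^n$-action;
\item[$\bullet$] we show that $\mathfrak N_n^G$ is spanned by linear actions on $\R P^n$ and by bundles over a circle with structure group $\Z_2$.
\end{enumerate}
It follows that, up to cobordism, the fixed data of commuting isometric involutions of closed hyperbolic manifolds obey only the restrictions that hold for all smooth manifolds.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Constant curvature can restrict the cobordism class of a closed manifold severely. Hamrick and Royster \cite{hr} used $(\Z_2)^k$-actions to prove that all closed flat manifolds of positive dimension bound. A closed hyperbolic manifold has zero rational Pontryagin classes, and it has a stably parallelizable finite cover \cite{su}. Its Stiefel--Whitney numbers are much harder to control, since the usual constructions pass to finite covers, and a cover of even degree destroys all of them.

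Chen \cite{ch} proved that nonbounding closed hyperbolic $n$-manifolds exist for all $n\geq4$ with $n\not\equiv3\pmod 4$. He combined the fixed point theory of involutions with the geodesic embedding theorem of Kolpakov, Reid and Slavich \cite{krs}. His theorem leaves open the dimensions $n\equiv 3\pmod 4$, and it does not determine which classes occur.

The standard examples of hyperbolic manifolds with many commuting involutions are the small covers \cite{dj} of compact right-angled hyperbolic polytopes. Such polytopes exist only in dimensions at most four (see \cite{pv}).

\subsection{Motivation and problems}
From now on $G=(\Z_2)^k$ with $k\geq0$. Manifolds need not be connected or orientable, and actions need not be effective. By a theorem of Stong \cite{st1}, the class of a closed $G$-manifold in the equivariant cobordism group $\mathfrak N_n^G$ carries the same information as the cobordism class of its \emph{fixed data}, that is, of its fixed set with the equivariant normal bundle. These data satisfy strong relations, expressed by the localization formulae of tom Dieck \cite{td} and Kosniowski--Stong \cite{ks}.

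For an isometric action on a hyperbolic manifold, the fixed components are totally geodesic and their normal bundles are flat. So one might expect further relations. We consider two questions.
\begin{enumerate}
\item[(Q1)] Which classes in $\mathfrak N_n^G$ contain an isometric action on a closed hyperbolic manifold?
\item[(Q2)] In particular, can the fixed data of a small cover, such as $\R P^n$, be realized modulo $2$ on a hyperbolic manifold when $n>4$?
\end{enumerate}
The closest earlier result that we know of is Chen's theorem, which is a partial answer to (Q1) for $k=0$.

\subsection{Statements of main results}
We answer (Q1) for all $k$ and $n$.

\begin{thm}\label{main}
Let $n\geq2$, and let $M^n$ be a closed smooth $G$-manifold.
\begin{enumerate}
\item[$(a)$] $M$ is equivariantly cobordant to a closed hyperbolic manifold $Y$ on which $G$ acts by isometries. The components of $Y$ can be taken arithmetic and defined over $\Q(\sqrt2)$.
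\item[$(b)$] Given real $G$-vector bundles $\xi_1,\dots,\xi_r$ on $M$, one can choose $Y$ and the cobordism so that each $\xi_i$ extends over the cobordism and restricts on $Y$ to a sum of $G$-line bundles.
\end{enumerate}
\end{thm}

\begin{rem}
One cannot require $Y$ to be connected for every class. For $G=(\Z_2)^2$, take the disjoint union of the trivial action and the effective linear action on $\R P^2$. Every action cobordant to it has both a fixed surface and an isolated fixed point, so it is disconnected. Note also that the theorem prescribes the fixed set of $Y$ only up to cobordism.
\end{rem}

The proof has a topological part and an arithmetic part. The first provides generators.

\begin{thm}\label{gen}
The group $\mathfrak N_n^G$ is spanned by the projective spaces $P(V)$ of $(n+1)$-dimensional representations $V$, together with the manifolds
$$(S(U)\times F)/(-1,\tau).$$
Here $S(U)$ is the unit circle of a $2$-dimensional representation of $G$, and $F^{n-1}$ is a closed $G$-manifold with a commuting involution $\tau$. For $n$ odd, the projective spaces may be omitted.
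\end{thm}

For $k=0$ this is essentially the theorem of Conner and Floyd \cite{cf2} on fibring over a circle. Generators of the second kind will be handled by induction on $n$. The projective spaces need a different idea, because a hyperbolic representative of $\R P^{2m}$ must have odd Euler characteristic.

\begin{thm}\label{proj}
Let $n\geq1$, let $E=\{\pm1\}^{n+1}$, and let $\rho_0,\dots,\rho_n$ be the coordinate characters of $E$. There is a closed arithmetic hyperbolic $n$-manifold $\cM_n$ with an isometric $E$-action such that
\begin{enumerate}
\item[$(a)$] the fixed set is finite, and each tangent representation is one of
$$T_j=\bigoplus_{i\neq j}\rho_i\otimes\rho_j,\qquad 0\leq j\leq n;$$
\item[$(b)$] the fixed set is the disjoint union of sets $\Phi_0,\dots,\Phi_n$ of odd cardinality, and the tangent representation on $\Phi_j$ is $T_j$.
\end{enumerate}
Thus $\cM_n$ is equivariantly cobordant to $P(\rho_0\oplus\cdots\oplus\rho_n)$.
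\end{thm}

Here and below, a hyperbolic manifold of dimension $0$ or $1$ is just a finite set or a union of circles. Theorem~\ref{main} has the following consequences. The first answers (Q2).

\begin{cor}\label{torus}
Let $n\geq2$, and let $(\Z_2)^n$ act effectively on a closed connected manifold $M^n$. Then there is an isometric $(\Z_2)^n$-action with finite fixed set on a closed hyperbolic $n$-manifold, in which every tangent representation occurs with the same parity as in $M$.
\end{cor}

\begin{cor}\label{normal}
Let $\nu$ be a real vector bundle of rank $m\geq2$ over a closed manifold $F^d$. Then some closed hyperbolic $(d+m)$-manifold has an isometric involution such that the $d$-dimensional part of its fixed set, with its normal bundle, is cobordant to $(F,\nu)$.
\end{cor}

The case $k=0$ also covers the dimensions left open in \cite{ch}; see Section~\ref{obs}.

Section~\ref{prelim} recalls two facts about fixed sets. In Section~\ref{oper} we define an operation on actions and prove Theorem~\ref{gen}. Section~\ref{arith} introduces arithmetic $G$-manifolds and embeds them as hypersurfaces. Theorem~\ref{proj} is proved in Section~\ref{model}, Theorem~\ref{main} in Section~\ref{circle}, and the corollaries in Section~\ref{obs}.

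\section{Equivariant cobordism and fixed sets}\label{prelim}

\subsection{$G$-pairs}
Representations and bundles are real and carry invariant metrics. We write $\R$ for the trivial representation or the trivial line bundle. The unit sphere and the projectivization of $V$ are $S(V)$ and $P(V)$, and $\lambda$ is the tautological line bundle on $P(V)$.

A \emph{$G$-pair} $(M,\xi)$ is a closed $G$-manifold with a finite, possibly empty, list $\xi$ of $G$-vector bundles of constant ranks. A cobordism of $G$-pairs is an equivariant cobordism over which the list extends. Operations on lists are performed term by term. If $W$ is a list of representations, then $(M,W)$ denotes $M$ with the product bundles.

\subsection{Two facts about fixed sets}
Stong \cite{st1} proved that a $G$-action without fixed points bounds equivariantly. Two isolated fixed points with the same tangent representation can be removed by attaching an equivariant $1$-handle. This gives the following criterion; compare \cite[Section 3.1]{lu}.

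\begin{thm}[Stong]\label{stong}
Two closed $n$-dimensional $G$-manifolds with finite fixed sets are equivariantly cobordant if each representation occurs with the same parity among their tangent representations.
\end{thm}

The second fact is a construction of Conner and Floyd \cite{cf1}. We need it with bundles, so we recall the proof.

\begin{lem}\label{cf}
Let $T$ be an involution of a $G$-pair $(M,\xi)$ that commutes with $G$. Let $\nu$ be the normal bundle of $M^T$, and let $\xi^\pm$ be the $(\pm1)$-eigenbundles of $T$ on $\xi|_{M^T}$. Then $(M,\xi)$ is cobordant to
$$\big(P(\nu\oplus\R),\ \xi^+\oplus(\xi^-\otimes\lambda)\big).$$
In particular, $(M,\xi)$ bounds if $T$ acts freely on $M$.
\end{lem}

\begin{proof}
Let $M_0$ be the complement of an invariant open tubular neighbourhood of $M^T$. In $M\times[0,1]$, identify $(x,1)$ with $(Tx,1)$ for $x\in M_0$, and identify the fibres of $\xi$ by $T$. Since $T$ is free on $M_0$, we obtain a cobordism after smoothing corners. One end is $(M,\xi)$. The other end is the disc bundle of $\nu$ with antipodal boundary points identified. This is $S(\nu\oplus\R)/\pm1$, and its bundle is the pull-back of $\xi|_{M^T}$ to $S(\nu\oplus\R)$, divided by $(-1,T)$.
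\end{proof}

\section{An operation on $G$-actions}\label{oper}

\subsection{Twisted products}
Put $G^+=G\times\langle\tau\rangle$, where $\tau$ has order two. Let $\varepsilon$ be the character of $G^+$ with kernel $G$.

\begin{defn}
Let $V$ be a nonzero representation of $G$, and let $(F,\eta)$ be a $G^+$-pair. Let $\tau$ act on $V$ by $-1$. The \emph{twisted product} is the $G$-pair
$$B(V;F,\eta)=\big((S(V)\times F)/\tau,\ (S(V)\times\eta)/\tau\big).$$
We call it a \emph{circle pair} if $\dim V=2$.
\end{defn}

The following properties are immediate.
\begin{enumerate}
\item[(B1)] The cobordism class of $B(V;F,\eta)$ depends only on $V$ and on the class of $(F,\eta)$.
\item[(B2)] If $Z$ is a closed $G$-manifold, then $Z\times B(V;F,\eta)=B(V;Z\times F,\eta)$, with $\tau$ acting trivially on $Z$.
\item[(B3)] $B(\R;F,\eta)$ is $(F,\eta)$ with the action restricted to $G$.
\item[(B4)] If $\chi$ is a character of $G$, then $B(\chi\otimes V;F,\eta)=B(V;F',\eta')$. Here $(F',\eta')$ is $(F,\eta)$ with each $g\notin\ker\chi$ acting as $g\tau$.
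\end{enumerate}
We write $(M,\xi)\equiv(M',\xi')$ if the disjoint union of these pairs is cobordant to a disjoint union of circle pairs. By (B2), this relation is preserved by taking the product with a closed $G$-manifold.

\begin{lem}\label{twisted}
Every $G$-pair of positive dimension is cobordant to a disjoint union of twisted products $B(V;F,\eta)$ with $\dim V\geq2$.
\end{lem}

\begin{proof}
We use induction on $k$, treating all dimensions and all lists at once.

Let $k=0$. By Thom's theorem \cite{th}, the unoriented cobordism ring $\mathfrak N_*$ is a polynomial ring with one generator in each dimension $n\neq2^j-1$. A manifold can serve as a generator exactly when its characteristic number $s_n$ is nonzero. For even $n$ we take $\R P^n$.

For odd $n$, write $n+1=2^p(2q+1)$ with $p,q\geq1$, and put $a=2^p$ and $b=n-a$. Consider $P(\lambda\oplus\R^b)\to\R P^a$, which is one of the manifolds studied in \cite{st2}. Its mod $2$ cohomology is $\F_2[x,y]/(x^{a+1},(x+y)y^b)$. So $x^iy^{n-i}$ is the top class for $0\leq i\leq a$, and
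$$s_n=\big\langle(x+y)^n+by^n,\,[P(\lambda\oplus\R^b)]\big\rangle=\sum_{i=0}^a\binom ni+b=\binom{n-1}{a}+b=1 \quad\text{in }\F_2.$$
The last equality holds because $b$ is odd and $2^p$ does not occur in the binary expansion of $n-1$. Thus this manifold is a generator. It equals $B(\R^{a+1};P(\varepsilon\oplus\R^b))$.

The bordism of a product of spaces $BO(m)$ is generated over $\mathfrak N_*$ by products of real projective spaces, with each bundle a sum of tautological bundles of the factors. Indeed, these classes span the mod $2$ homology; see \cite[\S17]{cf1}. So every pair is cobordant to a union of products of projective spaces and the generators above. If such a product has positive dimension, then so has one of its factors, and this factor exhibits the product as a twisted product with $\dim V\geq2$.

Now let $G=G'\times\langle T\rangle$, where $T$ has order two. By Lemma~\ref{cf}, it suffices to treat a pair
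\begin{equation}\label{pb}
\big(P(\nu\oplus\R),\ \xi^+\oplus(\xi^-\otimes\lambda)\big)
\end{equation}
built from a $G'$-pair $(Z;\nu,\xi^+,\xi^-)$. Here $T$ acts trivially on $Z$, and by $-1$, $+1$, $-1$ on $\nu$, $\xi^+$, $\xi^-$. The construction \eqref{pb} takes cobordisms of $G'$-pairs to cobordisms of $G$-pairs.

If $\dim Z>0$, we may assume by induction that this $G'$-pair is $B(V;F,(\nu',\eta^+,\eta^-))$ with $\dim V\geq2$. Then \eqref{pb} is
$$B\big(V;\,P(\nu'\oplus\R),\ \eta^+\oplus(\eta^-\otimes\lambda)\big).$$
If $\dim Z=0$, each orbit of $G'$ with more than one point bounds, together with its bundles, by the last sentence of Lemma~\ref{cf}. So we may assume that $Z$ is a point. Then \eqref{pb} is $B(\nu\oplus\R;\mathrm{pt},\xi^+\oplus(\xi^-\otimes\varepsilon))$, and $\dim(\nu\oplus\R)\geq2$.
\end{proof}

\begin{lem}\label{reduce}
If $V\neq0$ and $\dim U=2$, then
$$B(V\oplus U;F,\eta)\equiv B\big(V;\,P((\varepsilon\otimes U)\oplus\R)\times F,\ \eta\big).$$
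\end{lem}

\begin{proof}
Apply Lemma~\ref{cf} to $(P(V\oplus U),\lambda)$, with $T$ induced by $+1$ on $V$ and $-1$ on $U$. The fixed set is $P(V)\sqcup P(U)$. The two normal bundles are $\lambda\otimes U$ and $\lambda\otimes V$, and $T$ acts on $\lambda$ by $+1$ over $P(V)$ and by $-1$ over $P(U)$. Hence $(P(V\oplus U),\lambda)$ is cobordant to
\begin{equation}\label{two}
B\big(V;P((\varepsilon\otimes U)\oplus\R),\,\varepsilon\big)\ \sqcup\ B\big(U;P((\varepsilon\otimes V)\oplus\R),\,\varepsilon\otimes\lambda\big).
\end{equation}
To a $G$-manifold with a $G$-line bundle $\mu$, associate the $G$-pair obtained by dividing $(S(\mu)\times F,\,S(\mu)\times\eta)$ by $(-1,\tau)$. This construction respects cobordism, and it takes $(P(V\oplus U),\lambda)$ to $B(V\oplus U;F,\eta)$. It takes the first term of \eqref{two} to the right-hand side of the lemma. On the second term it can be performed in the fibre over $P(U)$, so the result is a circle pair.
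\end{proof}

\subsection{Proof of Theorem~\ref{gen}}
The theorem is the case of the empty list in the next statement.

\begin{prop}\label{genpairs}
Every $n$-dimensional $G$-pair is cobordant to a disjoint union of circle pairs and pairs $(P(V),W)$, where $\dim V=n+1$ and $W$ is a list of representations. For $n$ odd, circle pairs suffice.
\end{prop}

\begin{proof}
Let $U_1,\dots,U_m$ be representations of dimension two. Applying Lemma~\ref{reduce} $m$ times and then (B3), we get
\begin{equation}\label{planes}
B(\R\oplus U_1\oplus\cdots\oplus U_m;F,\eta)\equiv\prod_{i=1}^mP(U_i\oplus\R)\times(F,\eta).
\end{equation}

\noindent\textbf{Claim.} \emph{Every $G$-pair is $\equiv$ to a disjoint union of pairs $(\prod_iP(U_i\oplus\R),W)$ with $\dim U_i=2$.}

\smallskip
We use induction on the dimension. In dimension zero, orbits with more than one point bound, and the remaining points are empty products. In positive dimension, Lemma~\ref{twisted} reduces us to $B(V;F,\eta)$ with $\dim V\geq2$. If $\dim V$ is even, repeated use of Lemma~\ref{reduce} leads to a circle pair. If $\dim V=2m+1$, then by (B4) we may assume that $V=\R\oplus U_1\oplus\cdots\oplus U_m$. Since $m\geq1$, the claim follows from \eqref{planes} and the induction hypothesis for $(F,\eta)$.

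Finally, take $F$ to be a point and $\eta=W$ in \eqref{planes}, with $\tau$ acting trivially. This gives
$$\Big(\prod_iP(U_i\oplus\R),W\Big)\equiv\big(P(\R\oplus U_1\oplus\cdots\oplus U_m),W\big).$$
These pairs have even dimension, and the proposition follows.
\end{proof}

\section{Arithmetic $G$-manifolds}\label{arith}

\subsection{Lattices}
Let $\cO=\Z[\sqrt2]$, a principal ideal domain. An \emph{admissible lattice} of rank $n+1$ is a free $\cO$-module $L$ with a symmetric bilinear form such that
\begin{enumerate}
\item[$\bullet$] the determinant is a unit of $\cO$;
\item[$\bullet$] the form has signature $(n,1)$ under the inclusion $\cO\subset\R$;
\item[$\bullet$] the form is positive definite under the embedding $\sqrt2\mapsto-\sqrt2$.
\end{enumerate}
The negative lines in $L\otimes_\cO\R$ form a hyperbolic $n$-space $\Hy(L)$. Let $\Lambda(L)\subset O(L)$ be the subgroup preserving each of the two cones of negative vectors, so that $O(L)=\{\pm1\}\times\Lambda(L)$.

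We use two classical facts. First, $\Lambda(L)$ acts properly discontinuously and cocompactly on $\Hy(L)$ \cite{bh}. Second, there are only finitely many isometry classes of admissible lattices of each rank. This follows from the Hasse--Minkowski theorem and reduction theory \cite[\S\S66, 103]{om}.

\begin{defn}
An \emph{$L$-structure} on a manifold is a maximal atlas with values in $\Hy(L)$ whose transition maps are locally given by elements of $\Lambda(L)$. A closed $G$-manifold is \emph{arithmetic} if it is a finite disjoint union of $G$-manifolds, each with a $G$-invariant $L$-structure for some admissible $L$.

An \emph{arithmetic $G$-pair} is a finite disjoint union of pairs
$$\big(Y/A,\ (Y\times W)/A\big).$$
Here $A$ is an elementary abelian $2$-group, $Y$ is an arithmetic $(G\times A)$-manifold on which $A$ acts freely, and $W$ is a list of representations of $G\times A$.
\end{defn}

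A closed connected manifold with an $L$-structure is complete. Hence it is the quotient of $\Hy(L)$ by a torsion-free subgroup of finite index in $\Lambda(L)$. So the manifold underlying an arithmetic pair is hyperbolic, its components are arithmetic over $\Q(\sqrt2)$, and $G$ acts on it by isometries. The bundles are sums of $G$-line bundles, since each member of $W$ is a sum of characters.

\subsection{Separability}
We need the following known results.

\begin{thm}\label{sep}
Let $L$ be an admissible lattice.
\begin{enumerate}
\item[$(a)$] Every quasiconvex subgroup of $\Lambda(L)$ is closed in the profinite topology of $\Lambda(L)$.
\item[$(b)$] If $\Gamma\subset\Lambda(L)$ is torsion-free and of finite index, then its profinite completion $\widehat\Gamma$ is torsion-free.
\end{enumerate}
\end{thm}

For $n\leq2$ these statements are classical. In general, $\Lambda(L)$ is a cocompact arithmetic lattice of simplest type. By Bergeron, Haglund and Wise \cite{bhw,hw}, such a group is virtually the fundamental group of a compact special cube complex, and it satisfies $(a)$. Virtually compact special groups are good in the sense of Serre \cite{mz}: the map $H^*(\widehat\Gamma;C)\to H^*(\Gamma;C)$ is an isomorphism for every finite $\Gamma$-module $C$. Since $\Gamma$ has finite cohomological dimension, so has $\widehat\Gamma$. This implies $(b)$; see \cite[Chapter I, \S3]{se}.

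\subsection{Equivariant embeddings}
Let $L'=L\perp\langle1\rangle$. Then $L'$ is admissible, $\Hy(L)$ is a hyperplane in $\Hy(L')$, and $\Lambda(L)\subset\Lambda(L')$. The reflection in $\Hy(L)$ also belongs to $\Lambda(L')$. The next lemma is an equivariant form of the embedding theorem of \cite{krs}, which is likewise proved by separability.

\begin{lem}\label{embed}
Let $H$ be an elementary abelian $2$-group, and let $Y$ be a closed $H$-manifold with an invariant $L$-structure. Suppose that a subgroup $A\subset H$ acts freely on $Y$. Then there is a closed $H$-manifold $X$ with an invariant $L'$-structure such that
\begin{enumerate}
\item[(i)] $Y$ is an invariant embedded hypersurface of $X$, locally modelled on $\Hy(L)\subset\Hy(L')$, whose normal bundle is equivariantly trivial;
\item[(ii)] $A$ acts freely on $X$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $H$ is transitive on the components of $Y$. After dividing by the kernel of the action, which meets $A$ trivially, we may also assume that $H$ is effective. Since $H$ is abelian, the stabilizer of a component $\Hy(L)/\Gamma$ then acts effectively on that component. The lifts of its elements form a subgroup $\Delta\subset\Lambda(L)$ of finite index, with a homomorphism $c\colon\Delta\to H$ whose kernel is $\Gamma$. We have
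$$Y=H\times_\Delta\Hy(L).$$
An element of finite order in $\Delta$ fixes a point of $\Hy(L)$. As $A$ acts freely, the group $\Gamma_A=c^{-1}(A)$ is therefore torsion-free.

\smallskip
\noindent\textbf{Claim.} \emph{There is a normal subgroup $\Theta$ of finite index in $\Lambda'=\Lambda(L')$ such that}
\begin{enumerate}
\item[(1)] $\Theta\cap\Delta\subset\Gamma$;
\item[(2)] \emph{if $\gamma\in\Delta\Theta$ and $\gamma\Hy(L)$ meets $\Hy(L)$, then $\gamma\in\Delta$;}
\item[(3)] \emph{$\Gamma_A\Theta$ is torsion-free.}
\end{enumerate}

Each condition persists when $\Theta$ is made smaller, so we can treat them separately. Every subgroup of finite index in $\Lambda(L)$ acts cocompactly on $\Hy(L)$. It is therefore quasiconvex in $\Lambda'$, and closed by Theorem~\ref{sep}$(a)$.

For (1), choose $\Theta$ so that $\Gamma\Theta$ misses representatives of the finitely many nontrivial cosets of $\Gamma$ in $\Delta$.

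For (2), note that the elements $\gamma\in\Lambda'$ for which $\gamma\Hy(L)$ meets $\Hy(L)$ form finitely many double cosets of $\Delta$. This holds because $\Delta$ is cocompact on $\Hy(L)$ and $\Lambda'$ acts properly. Choose $\Theta$ so that the group $\Delta\Theta$ misses representatives of all these double cosets except $\Delta$.

For (3), note that all subgroups of finite index in $\Gamma_A$ are closed in $\Lambda'$. So the closure $\overline{\Gamma}_A$ of $\Gamma_A$ in $\widehat{\Lambda'}$ is its full profinite completion, which is torsion-free by Theorem~\ref{sep}$(b)$. Let $t\in\Lambda'$ have prime order. Its image in $\widehat{\Lambda'}$ is nontrivial, since $\Lambda'$ is residually finite. Hence the closed sets
$$\{u\in\widehat{\Lambda'}\mid utu^{-1}\in\overline{\Gamma}_A\,\overline\Theta\}$$
have empty intersection as $\Theta$ varies. By compactness one of them is empty. For this $\Theta$, the group $\Gamma_A\Theta$ contains no conjugate of $t$. As $\Lambda'$ has finitely many conjugacy classes of elements of finite order, (3) follows. This proves the claim.

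\smallskip
By (1), the formula $c'(\delta\theta)=c(\delta)$ defines a homomorphism $c'\colon\Delta\Theta\to H$. Put
$$X=H\times_{\Delta\Theta}\Hy(L').$$
By (3), the group $c'^{-1}(A)=\Gamma_A\Theta$ is torsion-free. So $X$ is a closed manifold, and $A$ acts freely on it. By (2), the natural immersion $Y\to X$ is injective. Its normal bundle is equivariantly trivial, because $\Delta$ fixes the generator of $\langle1\rangle$.
\end{proof}

\section{Hyperbolic models of projective spaces}\label{model}

\subsection{A moduli space of lattices}
Let $R=\cO[1/2]$. We use the ring homomorphism $R\to\F_7$ that sends $\sqrt2$ to $4$. Its kernel on $\cO$ is $\mathfrak p=(3+\sqrt2)$. Put $\kappa=1-\sqrt2$, a unit of $\cO$.

\begin{lem}\label{units}
A unit of $R$ is determined modulo squares of units by its signs under the two real embeddings and by the quadratic character of its image in $\F_7$. For $\kappa$ these three invariants are $(-,+,+)$.
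\end{lem}

\begin{proof}
The group $R^\times$ is generated by $-1$, $1+\sqrt2$ and $\sqrt2$. Hence it is also generated by $-1$, $\kappa$ and $2+\sqrt2$. The images of these three elements in $\F_7$ are $6$, $4$ and $6$. So their invariants are $(-,-,-)$, $(-,+,+)$ and $(+,+,-)$, and these are independent in $\{\pm\}^3$.
\end{proof}

\begin{rem}
The idea of detecting units by the real places and a single residue field is familiar from the \'etale models of rings of $2$-integers; see Dwyer and Friedlander \cite{df}.
\end{rem}

Give $\F_7^{n+1}$ the form for which the standard basis $b_0,\dots,b_n$ is orthonormal.

\begin{defn}
Let $\cM_n$ be the set of isomorphism classes of triples $(L,\varphi,x)$, where $L$ is an admissible lattice of rank $n+1$, the map $\varphi\colon L/\mathfrak pL\to\F_7^{n+1}$ is an isometry, and $x\in\Hy(L)$. The group $E$ of diagonal matrices with entries $\pm1$ acts on $\cM_n$ by
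$$g\cdot(L,\varphi,x)=(L,g\varphi,x).$$
\end{defn}

The automorphism group of $(L,\varphi)$ is the congruence subgroup
$$\Gamma(L)=\ker\big(O(L)\to GL(L/\mathfrak pL)\big).$$
It is torsion-free by Minkowski's lemma, since the completion of $\cO$ at $\mathfrak p$ is the ring of $7$-adic integers. Point stabilizers in $O(L)$ are finite, so $\Gamma(L)$ acts freely on $\Hy(L)$. Thus $\cM_n$ is a finite disjoint union of closed hyperbolic manifolds $\Hy(L)/\Gamma(L)$, one for each class of $(L,\varphi)$. The action of $E$ changes neither $L$ nor $x$, so $\cM_n$ is an arithmetic $E$-manifold.

\subsection{The fixed points}
For $0\leq j\leq n$, let $V_j$ be the space $\Q(\sqrt2)^{n+1}$ with an orthogonal basis $e_0,\dots,e_n$ satisfying
\begin{equation}\label{norms}
(e_j,e_j)=\kappa,\qquad (e_i,e_i)=1\quad(i\neq j).
\end{equation}
The group $E$ acts on $V_j$ by changing signs of coordinates. Let $\mathcal L_j$ be the set of $E$-invariant self-dual $\cO$-lattices in $V_j$.

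\begin{lem}\label{sandwich}
Put $L_0=\bigoplus_i\cO e_i$ and $\pi=\sqrt2$. A self-dual lattice $L\subset V_j$ belongs to $\mathcal L_j$ if and only if $\pi L_0\subset L\subset\pi^{-1}L_0$.
\end{lem}

\begin{proof}
Let $v=\sum v_ie_i\in L$. Changing the sign of the $i$-th coordinate subtracts $2v_ie_i$ from $v$. If $L$ is invariant, then $2v_ie_i\in L$. Pairing this vector with $v$ gives $2v_i^2\in\cO$, so $\pi v_i\in\cO$. Thus $L\subset\pi^{-1}L_0$, and dualizing gives $\pi L_0\subset L$. Conversely, these two inclusions imply that $2v_ie_i\in\pi L_0\subset L$.
\end{proof}

\begin{lem}\label{fixed}
The fixed set of $E$ on $\cM_n$ is in bijection with $\bigsqcup_j\mathcal L_j$. At a point corresponding to a member of $\mathcal L_j$, the tangent representation is $T_j$.
\end{lem}

\begin{proof}
Let $(L,\varphi,x)$ be a fixed point. For each $g\in E$ there is an isometry $\hat g\in O(L)$ with $\hat gx=x$ and $\varphi\hat g=g\varphi$. It is unique, because $\Gamma(L)$ acts freely. So $g\mapsto\hat g$ is an action of $E$ on $L$, and $\varphi$ is equivariant.

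Since $2$ is invertible in the principal ideal domain $R$, the module $L\otimes R$ is the orthogonal sum of its eigenmodules, and these are free. By reduction modulo $\mathfrak p$, the eigenmodule of each $\rho_i$ has rank one and all the others vanish. Hence
$$L\otimes R=Re_0\perp\cdots\perp Re_n,$$
where $E$ acts on $e_i$ through $\rho_i$, and $\varphi(e_i)$ is a nonzero multiple of $b_i$. The $\rho_i$ are distinct, so the invariant line $x$ is spanned by some $e_j$.

Each $(e_i,e_i)$ is a unit of $R$. It is a square modulo $\mathfrak p$, its conjugate is positive, and it is negative exactly when $i=j$. By Lemma~\ref{units}, we can rescale the $e_i$ by units of $R$ so that \eqref{norms} holds. This determines each $e_i$ up to sign. Since $\kappa$ maps to $4\in\F_7$, there is exactly one choice of signs with
\begin{equation}\label{level}
\varphi(e_j)=2b_j,\qquad\varphi(e_i)=b_i\quad(i\neq j).
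\end{equation}
So the fixed point determines $j$ and a canonical basis, and this basis identifies $L$ with a member of $\mathcal L_j$.

Conversely, let $L\in\mathcal L_j$. By Lemma~\ref{sandwich} we have $L\otimes R=\bigoplus_iRe_i$. Hence \eqref{level} defines an isometry $\varphi$, and $(L,\varphi,\R e_j)$ is a fixed point. The two constructions are mutually inverse.

Near such a point, $g$ acts as $\hat g$ does on $\Hy(L)$. So the tangent representation is $\mathrm{Hom}(x,x^\perp)=T_j$.
\end{proof}

\begin{lem}\label{odd}
The set $\mathcal L_j$ is finite and has odd cardinality.
\end{lem}

\begin{proof}
Let $\bar L=L_0/2L_0$, with the induced form taking values in $\cO/2\cO$. By Lemma~\ref{sandwich}, the map $L\mapsto\pi L/2L_0$ identifies $\mathcal L_j$ with the set $\mathcal C$ of submodules $C\subset\bar L$ such that $C=C^\perp$. One member of $\mathcal C$ is $\pi\bar L$.

Since $\kappa\equiv1\pmod\pi$, the form reduces modulo $\pi$ to the standard form on $\F_2^{n+1}$. Therefore $1+\pi S$ is an isometry of $\bar L$ for every symmetric matrix $S$ over $\F_2$. These isometries form a finite $2$-group, which acts on $\mathcal C$. It suffices to show that $\pi\bar L$ is its only fixed point.

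Let $C\in\mathcal C$ be fixed. Suppose that $C$ contains a vector $v$ whose reduction $\bar v\in\F_2^{n+1}$ is nonzero. Then $C$ contains $\pi S\bar v$ for every symmetric $S$. Choose $i$ with $\bar v_i=1$, and write $I_{il}$ for the matrix units. The symmetric matrices $I_{ii}$ and $I_{il}+I_{li}$, for $l\neq i$, send $\bar v$ to a basis of $\F_2^{n+1}$. Hence $\pi\bar L\subset C$. It follows that $C=C^\perp\subset(\pi\bar L)^\perp=\pi\bar L$, which contradicts $\bar v\neq0$. Thus $C\subset\pi\bar L$, and taking orthogonal complements gives $C=\pi\bar L$.
\end{proof}

\noindent\emph{Proof of Theorem~\ref{proj}.} Let $\Phi_j$ be the set of fixed points corresponding to $\mathcal L_j$. Lemmas~\ref{fixed} and \ref{odd} give $(a)$ and $(b)$. The action of $E$ on $P(\rho_0\oplus\cdots\oplus\rho_n)$ has $n+1$ fixed points, with tangent representations $T_0,\dots,T_n$. So the last assertion follows from Theorem~\ref{stong}. \hfill$\Box$

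\section{Hyperbolic models of circle pairs}\label{circle}

\subsection{Replacing an interval}
The product of a circle and a manifold $Y$ is made of four copies of $Y\times[0,1]$. We replace each copy by a hyperbolic manifold with two totally geodesic copies of $Y$ as its boundary. Such replacements go back to the strict hyperbolization of Charney and Davis \cite{cd}. The use of a geodesic embedding and an involution to change the cobordism class of a hyperbolic manifold is due to Chen \cite{ch}.

\begin{prop}\label{step}
Let $(F,\eta)$ be an arithmetic $G^+$-pair, and let $U=\chi_1\oplus\chi_2$ be a $2$-dimensional representation of $G$. Then $B(U;F,\eta)$ is cobordant to an arithmetic $G$-pair.
\end{prop}

\begin{proof}
We may assume that $(F,\eta)=(Y/A,(Y\times W)/A)$, where $Y$ has a $(G^+\times A)$-invariant $L$-structure and $A$ acts freely on $Y$.

Let $Q$ be any compact $(G^+\times A)$-manifold on which $A$ acts freely, and whose boundary is divided into two disjoint closed invariant parts $\partial_1Q$ and $\partial_2Q$. Form the closed manifold
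$$D(Q)=\big(Q\times\{\pm1\}^2\big)/\sim,$$
where $(q,s_1,s_2)\sim(q,-s_1,s_2)$ for $q\in\partial_1Q$, and $(q,s_1,s_2)\sim(q,s_1,-s_2)$ for $q\in\partial_2Q$. Let $g\in G$, $\tau$ and $a\in A$ act by
\begin{align*}
g(q,s_1,s_2)&=(gq,\chi_1(g)s_1,\chi_2(g)s_2),\\
\tau(q,s_1,s_2)&=(\tau q,-s_1,-s_2),\\
a(q,s_1,s_2)&=(aq,s_1,s_2).
\end{align*}
No identification changes both signs. Hence $A^+=\langle\tau\rangle\times A$ acts freely on $D(Q)$, and we obtain a $G$-pair
$$\mathcal P(Q)=\big(D(Q)/A^+,\ (D(Q)\times W)/A^+\big).$$

Let $X\supset Y$ be given by Lemma~\ref{embed}, applied with $H=G^+\times A$. Let $N$ be $X$ cut open along $Y$. Its boundary consists of two invariant copies of $Y$, which we take as $\partial_1N$ and $\partial_2N$. We compare three choices of $Q$.

\smallskip
(i) \emph{$\mathcal P(Y\times[0,1])=B(U;F,\eta)$.} Indeed, identifying $[0,1]$ with a quadrant of $S(U)$ identifies $D(Y\times[0,1])$ equivariantly with $S(U)\times Y$.

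(ii) \emph{$\mathcal P(X)$ bounds.} Here the boundary is empty, so changing the sign of $s_1$ induces a free involution of $\mathcal P(X)$ that commutes with $G$. Now apply Lemma~\ref{cf}.

(iii) \emph{$\mathcal P(N)$ is arithmetic.} Near its boundary, $N$ has charts with values in a half-space bounded by $\Hy(L)$. Extend them across the seams of $D(N)$ by the reflection in $\Hy(L)$. This reflection lies in $\Lambda(L')$. So $D(N)$ acquires an $L'$-structure, and this structure is preserved by the two sign changes and by the action of $G^+\times A$ on $N$.

\smallskip
Write a tubular neighbourhood of $Y$ in $X$ as $Y\times[-2,2]$, and identify $N$ with the closure of its complement. Introduce corners in $X\times[0,1]$ along the four copies $Y\times\{\pm1,\pm2\}$ of $Y$ in $X\times\{1\}$. Then $X\times[0,1]$ becomes an equivariant cobordism from $N$ to $X\sqcup(Y\times[-1,1])$. Its side boundary consists of the two cylinders $Y\times[-2,-1]$ and $Y\times[1,2]$, and $A$ acts freely on the whole cobordism.

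Glue four copies of this cobordism along the two cylinders, as in the definition of $D(Q)$, and divide by $A^+$. We obtain a cobordism of $G$-pairs from $\mathcal P(N)$ to $\mathcal P(X)\sqcup\mathcal P(Y\times[0,1])$. The proposition now follows from (i)--(iii).
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
We show by induction on $n\geq0$, for all $k$ at once, that every $n$-dimensional $G$-pair is cobordant to an arithmetic $G$-pair. By Proposition~\ref{genpairs}, there are two cases to consider.

First consider $(P(V),W)$. If $n=0$, this is a point with a list of representations, which is arithmetic. If $n\geq1$, split $V$ into characters. This gives a homomorphism $G\to E$ along which $\rho_0\oplus\cdots\oplus\rho_n$ pulls back to $V$. Let $G$ act through this homomorphism on the cobordism of Theorem~\ref{proj}, and equip the cobordism with the product bundles. Then $(P(V),W)$ is cobordant to the arithmetic pair $(\cM_n,W)$.

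Next consider a circle pair $B(U;F,\eta)$. The $G^+$-pair $(F,\eta)$ has dimension $n-1$. By the induction hypothesis and (B1), we may assume that it is arithmetic. Then Proposition~\ref{step} applies. This completes the induction.

The representative can be made nonempty by adding two copies of $\cM_n$ with trivial action and trivial bundles. As noted in Section~\ref{arith}, an arithmetic pair has all the properties required in $(a)$ and $(b)$. \hfill$\Box$

\section{Observations on fixed sets and characteristic numbers}\label{obs}

Taking fixed sets in an equivariant cobordism gives a cobordism of fixed data. In particular, the parity of the number of isolated fixed points with a given tangent representation is a cobordism invariant.

\medskip
\noindent\emph{Proof of Corollary~\ref{torus}.} Let $G=(\Z_2)^n$. On a connected effective $G$-manifold, the tangent representation at each fixed point is faithful. A faithful $n$-dimensional representation of $G$ has no trivial summand. So a closed connected effective $G$-manifold of dimension $n$ has a finite fixed set.

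Let $Y$ be a hyperbolic representative of $M$. Let $Y'$ be the union of those components of $Y$ that contain a fixed point with faithful tangent representation. These components are invariant and effective. Hence $Y'$ has a finite fixed set, and all its tangent representations are faithful. Each faithful representation occurs equally often in $Y'$ and in $Y$, so it occurs in $Y'$ with the same parity as in $M$. The other representations occur in neither $Y'$ nor $M$. If $Y'$ is empty, we use instead two copies of $\cM_n$, on which $E/\{\pm1\}\cong G$ acts. \hfill$\Box$

\medskip
\noindent\emph{Proof of Corollary~\ref{normal}.} Multiplication by $-1$ on $\nu$ induces an involution of $P(\nu\oplus\R)$. Its fixed set consists of $F$, with normal bundle $\nu$, and of $P(\nu)$, whose dimension is $d+m-1>d$. Apply Theorem~\ref{main} with $k=1$. \hfill$\Box$

\medskip
Finally, take $k=0$. The group $\mathfrak N_n$ is nonzero for $n\neq1,3$. A nonbounding manifold has a nonbounding component, and a manifold with odd Euler characteristic has a component with odd Euler characteristic. So Theorems~\ref{main} and \ref{proj} give the following extension of \cite{ch}.

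\begin{cor}
For every $n\geq2$ with $n\neq3$, there is a closed connected hyperbolic $n$-manifold that does not bound. For $n$ even it can be chosen with odd Euler characteristic.
\end{cor}

\end{document}
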